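# Best uniform approximation of $x^{-\alpha}$ on $[1,\infty)$ by exponential sums and other sums of dilates

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\alpha>0$, the minimal error in the uniform approximation of $x^{-\alpha}$ on $[1,\infty)$ by sums of $n$ real exponentials is shown to be asymptotic to
$$\frac{4\sqrt\pi}{\Gamma(\alpha)}\Big(\frac{32\alpha n}{e^2}\Big)^{\alpha/2-1/4}e^{-\pi\sqrt{2\alpha n}}.$$
This proves a conjecture of Braess and Hackbusch on the exponent and determines the factor in front of it. The result is a case of one formula for sums of dilates of a sign-regular kernel. That formula also gives the error $4e^{-\pi\sqrt n}(1+o(1))$ for the approximation of $e^{-r}$ by $n$ Gaussians, and it yields Stahl's constant for the Cauchy kernel.

## 1. Introduction

Let $\mathcal E_n$ be the set of *exponential sums* $\sum_{j=1}^na_je^{-s_jx}$ with $a_j\in\mathbb R$ and $s_j>0$. The *minimal error* for a function $f$ on an interval $I$ is
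$$E_n(f,I):=\inf_{g\in\mathcal E_n}\|f-g\|_I,\tag{1.1}$$
where $\|\cdot\|_I$ is the sup norm. We write $E_{nn}(f,I)$ for the corresponding error of real rational functions of degree at most $n$. These are the two classical families of nonlinear approximation theory (cf. [Br1]).

For rational functions the approximation of powers is well understood. Newman [Ne] discovered root-exponential convergence, Ganelius [Ga] and Vjacheslavov [Vj] found the exponent, and Stahl [St1, St2] found the coefficient. After the substitution $x\mapsto1/x$, his theorem reads
$$\lim_{n\to\infty}e^{2\pi\sqrt{\alpha n}}E_{nn}(x^{-\alpha},[1,\infty))=4^{1+\alpha}|\sin\pi\alpha|.\tag{1.2}$$
The proof works with numerators and denominators through multipoint Padé approximation. Exponential sums have no such algebraic structure.

The same problem for exponential sums arises wherever variables have to be separated: in energy denominators of quantum chemistry, in tensor methods, and in fast convolution (cf. [BH2, BM]). With $x=r^2$ it becomes approximation by Gaussians. The following upper estimates are known.
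$$\begin{aligned}
E_n(x^{-1},[1,\infty))&=O(e^{-\pi\sqrt n})&&\text{in [BH1, BH2]},\\
E_n(x^{-1/2},[1,\infty))&=O(e^{-\pi\sqrt{n/2}})&&\text{in [BH2]}.
\end{aligned}$$
Root-exponential bounds for the approximation of $e^{-r}$ by Gaussians, in several norms, are due to Kutzelnigg [Ku] and Braess [Br2].

Computed best approximations converge faster than these bounds indicate. Braess and Hackbusch conjectured in [BH1] that the true exponent for $1/x$ is $-\pi\sqrt{2n}$. Their data have been fitted by a multiple of $\log(2+n)e^{-\pi\sqrt{2n}}$ for $1/x$, and by $4e^{-\pi\sqrt n}$ for $1/\sqrt x$ (cf. [BH2, Ha]). To our knowledge these formulas have remained unproved.

We determine the exact asymptotic error for all $\alpha>0$. The method applies to a class of kernels that contains both classical families.

## 2. The results

**Theorem 1.** *For every $\alpha>0$,*
$$\lim_{n\to\infty}n^{1/4-\alpha/2}\,e^{\pi\sqrt{2\alpha n}}\,E_n(x^{-\alpha},[1,\infty))=\frac{4\sqrt\pi}{\Gamma(\alpha)}\Big(\frac{32\alpha}{e^2}\Big)^{\alpha/2-1/4}.\tag{2.1}$$

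For the general result, let $K$ be a positive, bounded, continuous function on $(0,\infty)$ with two properties.

**(K1)** $\det[K(x_is_j)]\ne0$ whenever $0<x_1<\dots<x_p$ and $0<s_1<\dots<s_p$.

**(K2)** The distributional Fourier transform $M(\xi)=\int K(e^v)e^{i\xi v}\,dv$ has, for $\xi>1$, the form
$$M(\xi)=B(\xi)\,\xi^{\gamma}\exp\big(-\tfrac\pi2\xi+i\omega(\xi\log\xi-\xi)\big).$$
Here $\gamma\in\mathbb R$, $-1\le\omega\le1$, $B^{(j)}(\xi)=O(\xi^{-j})$ for all $j\ge0$, and $|B(\xi)|\to\kappa>0$ as $\xi\to\infty$.

The rate $\pi/2$ is a normalization, since $K(y)$ can be replaced by $K(y^p)$. For the following kernels (K1) is classical [Ka], and (K2) follows from Stirling's formula.

| $K(y)$ | $M(\xi)$ | $\gamma$ | $\kappa$ | $\omega$ |
|---|---|---|---|---|
| $e^{-y}$ | $\Gamma(i\xi)$ | $-1/2$ | $\sqrt{2\pi}$ | $1$ |
| $e^{-1/y}$ | $\Gamma(-i\xi)$ | $-1/2$ | $\sqrt{2\pi}$ | $-1$ |
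| $(1+y^2)^{-p}$, $p>0$ | $\Gamma(\frac{i\xi}2)\Gamma(p-\frac{i\xi}2)/(2\Gamma(p))$ | $p-1$ | $2^{1-p}\pi/\Gamma(p)$ | $0$ |

We approximate functions
$$F(x)=\int_0^\infty K(xs)\,\varphi(s)\,\frac{ds}s,\qquad x>0,\tag{2.2}$$
where $\varphi\ge0$ is integrable with respect to $ds/s$ and $\varphi(s)\sim cs^\alpha$ as $s\to0$, with $c,\alpha>0$. We assume one of the following.

**(I)** $\log\varphi$ is locally bounded on $(0,\infty)$, and $\log\varphi(s)\sim-s$ as $s\to\infty$.

**(II)** $\log\varphi$ is locally bounded on $(0,1)$, and $\varphi=0$ on $(1,\infty)$.

No smoothness of $\varphi$ is required. Let $E_n^K(F)$ be the infimum of $\|F-\sum_{j=1}^na_jK(s_j\,\cdot)\|_{(0,\infty)}$ over all $a_j\in\mathbb R$ and $s_j>0$.

**Theorem 2.** *As $n\to\infty$,*
$$E_n^K(F)\sim2^{1+\alpha}\kappa c\,\Big(\frac{8\alpha n}{e^2}\Big)^{g/2}e^{-\pi\sqrt{2\alpha n}},\qquad g=\begin{cases}\gamma+\alpha&\text{in case (I)},\\ \gamma&\text{in case (II)}.\end{cases}\tag{2.3}$$
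*The same holds if the coefficients $a_j$ are required to be nonnegative.*

**Remarks.** (1) Theorem 1 is the case $K(y)=e^{-y}$, $\varphi(s)=s^\alpha e^{-s}/\Gamma(\alpha)$, in which $F(x)=(1+x)^{-\alpha}$. In particular,
$$E_n(x^{-1},[1,\infty))\sim10.22\ldots\,n^{1/4}e^{-\pi\sqrt{2n}},\qquad E_n(x^{-1/2},[1,\infty))\sim4e^{-\pi\sqrt n}.$$
So the conjectured exponent and the constant $4$ are correct, while the logarithmic factor must be replaced by $n^{1/4}$. By (1.2), for noninteger $\alpha$ exponential sums need asymptotically twice as many terms as rational functions.

(2) Take the same $\varphi$, with $K(y)=e^{-1/y}$ and $x=4/r^2$. Then $F$ is the Matérn function $\frac2{\Gamma(\alpha)}(r/2)^\alpha K_\alpha(r)$, where $K_\alpha$ is the modified Bessel function. Its best approximation by Gaussians therefore also obeys (2.1). For $\alpha=1/2$,
$$\inf_{a_j\in\mathbb R,\ t_j>0}\ \sup_{r\ge0}\Big|e^{-r}-\sum_{j=1}^na_je^{-t_jr^2}\Big|\sim4e^{-\pi\sqrt n}.$$

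(3) Take $K(y)=1/(1+y^2)$ and $F(x)=(1+x^2)^{-\alpha}$ with $0<\alpha<1$. Then $\varphi(s)=\frac2\pi\sin(\pi\alpha)\,s^{2\alpha}(1-s^2)^{-\alpha}$ on $(0,1)$. Case (II), with $2\alpha$ in place of $\alpha$, gives $4^{1+\alpha}\sin(\pi\alpha)\,e^{-2\pi\sqrt{\alpha n}}$. In the variable $1+x^2$ this is (1.2) for partial fractions with real poles. The best rational approximants are known to have real poles in this range of $\alpha$ [SS].

(4) Complex exponents $s_j$ are not covered, and we obtain no rate of convergence in (2.3).

The proof uses the fact that $o(\sqrt n)$ terms can be wasted without changing (2.3). It is therefore enough to construct quadrature formulas for (2.2) whose errors nearly equioscillate.

Several ingredients are borrowed. The lower bound is de la Vallée Poussin's argument combined with Descartes' rule (cf. [Br1]), and the comparison of measures is in the spirit of Markov–Krein theory [KS]. The use of contour integrals for quadrature errors follows [TM]. Node densities that decrease linearly on the logarithmic scale occur in [Ga, St2, TNW, HHT]. The Airy function plays the role it has at the soft edge in the asymptotics of orthogonal polynomials.

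## 3. A comparison principle

For a finite signed measure $\lambda$ on $(0,\infty)$ put $\mathcal K\lambda(x):=\int K(xs)\,d\lambda(s)$.

By continuity, the determinants of a given order in (K1) all have the same sign. Suppose the minors of each order of a matrix $\mathbf A$ are nonzero and of one sign, and let $\mathbf c\neq0$. Then $\mathbf{Ac}$ has at most as many sign changes as $\mathbf c$, even if the zero entries of $\mathbf{Ac}$ are given arbitrary signs [Ka, Chapter 5]. This has two consequences.

**(D1)** If $\lambda$ is nonnegative outside a set of $N$ points, then $\mathcal K\lambda$ has at most $2N$ sign changes. To see this, split $\lambda$ into at most $2N+1$ consecutive parts of constant sign and use the multilinearity of determinants.

**(D2)** Suppose a nontrivial sum $\sum c_iK(x_is)$, with increasing $x_i$, is nonnegative on an interval and vanishes at $N$ interior points. Then $(c_i)$ has at least $2N$ sign changes.

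**Lemma 1.** *Let $\mu_0,\mu,\nu$ be finite positive measures, and put $F=\mathcal K\mu_0$ and $R=\mathcal K(\mu-\nu)$.*

(a) *If $\mu\le\mu_0$, and $R$ takes values of alternating sign and modulus at least $\varepsilon$ at $2n+2$ points, then $E_n^K(F)\ge\varepsilon$.*

(b) *If $\mu\ge\mu_0$, $\nu$ consists of $N$ atoms, and $|R|\le\varepsilon$, then $E^K_{N+3}(F)\le\varepsilon$, even with nonnegative coefficients.*

*Proof.* (a) Suppose that a signed measure $\nu_0$ with $n$ atoms satisfies $|F-\mathcal K\nu_0|<\varepsilon$. Then $\mathcal K(\mu_0-\mu+\nu-\nu_0)$ has at least $2n+1$ sign changes, contrary to (D1).

(b) We may enlarge $\varepsilon$ slightly, so that $|R|<\varepsilon$. We may also restrict $\mu_0$ to a large compact interval $S$, since this changes $F$ arbitrarily little.

Fix a finite set of points $x_i\ne1$. Among the positive measures $\nu_0$ on $S$ for which $R_0:=\mathcal K(\mu_0-\nu_0)$ satisfies $|R_0(x_i)|\le\varepsilon$ for all $i$, choose one that minimizes $\int K\,d\nu_0$. The measure $\mu_0$ satisfies the constraints strictly, so Lagrange multipliers $c_i$ exist. They have the following properties:

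- $K(s)-\sum c_iK(x_is)$ is nonnegative on $S$ and vanishes on the support of $\nu_0$;
- $R_0(x_i)=\varepsilon\operatorname{sign}c_i$ whenever $c_i\neq0$.

By (D2), $\nu_0$ has finitely many atoms, say $n$. At least $n-2$ of them are interior to $S$. Deleting the coefficient of $K(s)$ removes at most two sign changes, so $(c_i)$ has at least $2n-6$ sign changes. Hence so has
$$R-R_0=\mathcal K(\mu-\mu_0+\nu_0-\nu).$$
Now (D1) gives $n\le N+3$.

The mass of $\nu_0$ is at most $\int K\,d\mu_0/\min_SK$. Let $\{x_i\}$ increase to a dense set and take a weak limit of the measures $\nu_0$. The limit has at most $N+3$ atoms, and its error is at most $\varepsilon$ everywhere. ∎

## 4. Two quadrature formulas

Put $\sigma=1$ in case (I) and $\sigma=-1$ in case (II). We construct two formulas, distinguished by a sign $\pm$. The upper sign will give the upper estimate and the lower sign the lower estimate.

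The construction involves large constants $\beta$ and $P$, which depend only on $\alpha$ and $\gamma$ and are fixed in §5. A number $\delta\in(0,1/2)$ is fixed, and a real parameter $L$ tends to infinity. Constants $C$ and implied constants do not depend on $L$.

On the quadrant $Q:=\{\operatorname{Re}s\ge0,\ \operatorname{Im}s\ge0\}$ define
$$h:=L^{1/4},\qquad s_0:=e^{(h-L)/\alpha},\qquad \ell(s):=L+\alpha\log\frac{s+s_0}{s+1},$$
$$\rho(s):=\frac2\pi\Big(\ell(s)+\gamma\log\ell(s)\pm\beta\,\frac s{1+s}\log L\Big),\qquad T:=\rho(\infty)=\frac2\pi L+O(\log L).\tag{4.1}$$
For $s$ well below $T$, the function $\rho/2\pi$ will be the number of nodes per unit of $\log s$. On $Q$ we have $h\le\operatorname{Re}\ell\le L$ and
$$\operatorname{Re}\rho=\tfrac2\pi\operatorname{Re}\ell+O(\log L),\qquad \operatorname{Im}\rho,\ \Big(s\frac d{ds}\Big)^j\rho=O\Big(\frac{\log L}{1+|s|}\Big)\quad(j\ge1).\tag{4.2}$$
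Also $\rho-T=O(|s|^{-1}\log L)$ for $|s|\ge1$.

The *model density* and the *phase* are
$$m(s):=s^\alpha L^{\pm s/(1+s)}\Big(1+\frac sT\Big)^{-P}\cdot\begin{cases}e^{-s}&\text{in case (I)},\\(1-s^2/T^2)^{1/2}&\text{in case (II)},\end{cases}\tag{4.3}$$
$$\Phi(s):=i\int_T^s\rho(z)\Big(1-\frac{z^2}{T^2}\Big)^{\sigma/2}\frac{dz}z.\tag{4.4}$$
The roots are positive on $(0,T)$ and are continued through $Q$. Put $d\mu:=\operatorname{Re}m(s)\,ds/s$ on $(0,\infty)$. In case (II) this measure is carried by $(0,T]$.

The function $\Phi$ maps $(0,T)$ monotonically onto the negative imaginary axis. On $(T,\infty)$ it is real and has the sign $\sigma$.

On the imaginary axis write $s=i\tau$, $\tau=e^u$, and $w:=(1+\tau^2/T^2)^{\sigma/2}$. Then
$$\frac d{du}\Phi(i\tau)=i\rho(i\tau)\,w.\tag{4.5}$$
Let $\langle f\rangle$ denote the mean of $\operatorname{Re}f$ over the quarter circle $|s|=\tau$ in $Q$. The function $\operatorname{Re}\Phi(i\tau)+\frac\pi2\langle\rho\rangle$ tends to $0$ as $\tau\to0$, and its derivative in $u$ is $(1-w)\operatorname{Im}\rho(i\tau)$. Since $|1-w|\le\min(\tau/T,\tau^2/T^2)$, we obtain from (4.2)
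$$\operatorname{Re}\Phi(i\tau)=-\frac\pi2\langle\rho\rangle+O\Big(\frac{\log L}L\log\Big(2+\frac\tau T\Big)\Big).\tag{4.6}$$

In case (II) the last logarithm can be dropped, because $|1-w|\le1$. Thus $\operatorname{Re}\Phi$ is bounded on $Q$ and nonpositive on its boundary, and hence negative inside.

In case (I) we have $\Phi'(s)\to1$ as $s\to\infty$, and
$$\Phi(s)=s+O\big(T+L^{-1}\log L\,\log|s|\big)\qquad\text{for }|s|\ge T.\tag{4.7}$$
By (4.6) and (4.7), at each point of the imaginary axis either $\operatorname{Re}\Phi<0$ or $\operatorname{Im}\Phi>0$. On small quarter circles $\operatorname{Re}\Phi\le0$, and on large ones $\operatorname{Im}\Phi\ge0$. So the image of the boundary of $Q\cap\{r\le|s|\le1/r\}$ misses the open fourth quadrant when $r$ is small. By the argument principle $\Phi$ omits that quadrant. Hence $0<\arg\Phi<3\pi/2$ inside $Q$.

In case (I) put $\zeta:=(3\Phi/4)^{2/3}$. This function maps the interior of $Q$ into the upper half-plane. It is real and analytic on $(0,\infty)$, with positive derivative. Define
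$$\Theta(\Phi):=\frac12\Big(1+i\,\frac{\operatorname{Bi}(\zeta)}{\operatorname{Ai}(\zeta)}\Big)\ \text{ in case (I)},\qquad \Theta(\Phi):=\frac{e^\Phi}{e^\Phi-1}\ \text{ in case (II)}.\tag{4.8}$$
The zeros $\zeta_j$ of $\operatorname{Ai}$ are negative. The connection formulas and asymptotics of the Airy functions [Ol, Chapter 11] give, as $\Phi\to\infty$ in case (I),
$$\begin{aligned}
\Theta&=ie^\Phi\big(1+O(1/\Phi)\big)&&\text{for }0\le\arg\Phi\le\pi,\\
\Theta&=\frac U{1+U},\quad U=ie^\Phi\big(1+O(1/\Phi)\big)&&\text{for }\pi\le\arg\Phi\le\tfrac{3\pi}2.
\end{aligned}\tag{4.9}$$
In case (II) we have $\Theta=U/(1+U)$ with $U=-e^\Phi$. Finally, put
$$G(u):=m(i\tau)\,\Theta(\Phi(i\tau)).$$

**Lemma 2.** *There is a finite positive discrete measure $\nu$ such that*
$$\int f\,d(\mu-\nu)=2\operatorname{Re}\int_{-\infty}^\infty f(ie^u)\,G(u)\,du\tag{4.10}$$
*for every $f$ that is bounded and analytic on $Q\setminus\{0\}$ and real on $(0,\infty)$. For $t\le1$, the number of atoms of $\nu$ in $[t,\infty)$ is $|\Phi(t)|/2\pi+O(1)$, and $\nu((0,t])\le CL^2t^\alpha$.*

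*Proof.* The only poles of $m\,\Theta(\Phi)$ in $Q$ are simple poles $t_j\in(0,T)$. In case (II) the function is bounded near $T$. Between the poles we have $2\operatorname{Re}(m\,\Theta(\Phi))=\operatorname{Re}m$ on $(0,\infty)$.

Integrate $fm\,\Theta(\Phi)/s$ along the positive axis, passing above the poles, and take twice the real part. The result is $\int f\,d\mu-\sum w_jf(t_j)$, where
$$w_j=\frac{2\pi\theta_j\,m(t_j)}{t_j|\Phi'(t_j)|}>0 .$$
Here $\theta_j=1$ in case (II). In case (I) the Wronskian $1/\pi$ of $\operatorname{Ai}$ and $\operatorname{Bi}$ gives $\theta_j=|\zeta_j|^{1/2}/(\pi\operatorname{Ai}'(\zeta_j)^2)$, which is bounded.

We now turn the contour onto the imaginary axis. On large quarter circles $m\,\Theta(\Phi)$ tends to zero, by (4.3), (4.7) and (4.9), if $P$ is large. As $s\to0$ we have $\Phi(s)=i\rho(0)\log s+\text{const}+o(1)$. Hence there are arbitrarily small quarter circles on which $\operatorname{Re}U>0$. On these $|\Theta|\le1$, while $m\to0$. This proves (4.10) with $\nu=\sum w_j\delta_{t_j}$.

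By (4.9), $|\Phi(t_j)|=2\pi j+O(1)$ when the nodes are numbered in decreasing order. For $t\le1$ there are thus $O(L)$ nodes in $[t/e,t]$, each of weight $O(Lt^\alpha)$. The remaining assertions follow. ∎

## 5. The error of the quadrature formulas

Put $R:=\mathcal K(\mu-\nu)$ and
$$\varepsilon:=2\kappa(2/\pi)^\gamma e^{-L}.\tag{5.1}$$
Write $G=Ae^{i\vartheta}$, where $\vartheta(u):=\operatorname{Im}\Phi(i\tau)-\tau$ in case (I) and $\vartheta(u):=\operatorname{Im}\Phi(i\tau)$ in case (II). From now on primes denote derivatives in $u$. Define
$$q:=\vartheta',\qquad V:=\omega\log q-u,\qquad \Omega:=\frac{2\kappa\,q^\gamma|A|}{\varepsilon\,|V'|^{1/2}},\qquad b(\tau):=\Big\langle\frac s{1+s}\Big\rangle .$$
The formula $\operatorname{Re}\frac s{1+s}=\frac{\operatorname{Re}s+\tau^2}{|1+s|^2}$ shows that $\frac{\tau}{2(1+\tau)}\le b(\tau)\le1$.

**Lemma 3.** *Let $\beta\ge4\alpha+6$, and let $L$ be large.*

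(a) *For all $u$ and $j\geq0$ we have $A^{(j)}=O((\log L)^j|A|)$, $\arg A=O(\log L)$, $q^{(j)}=O(L)$, and*
$$|A|\le C\varepsilon\,L^{\alpha+|\gamma|+1\mp\beta b(\tau)}\min(1,\tau/s_0)^\alpha\,(1+\tau/T)^{\alpha+2-P}.\tag{5.2}$$

(b) *For $\tau\le L^{3/2}$ we have $q\ge h/2$ and $q^{(j)}=O(q)$. For $\tau\le eT/\delta$ we have $V'\le-1/C$. For $eT/\delta\le\tau\le L^{3/2}$ we have $V(u)\le V(\log(eT/\delta))+o(1)$.*

(c) *With the upper sign, $\Omega\le1+o(1)$ for $\tau\le T/\delta$. With the lower sign, $\Omega\ge1-o(1)$ for $Ls_0\le\tau\le T/\delta$.*

*Proof.* We begin with $q$. Put $q_*:=Tw-\tau$ in case (I) and $q_*:=Tw$ in case (II). By (4.5),
$$q=q_*+(\operatorname{Re}\rho(i\tau)-T)\,w.\tag{5.3}$$
The function $q_*$ is comparable to $T^2/(T+\tau)$. It satisfies $q_*^{(j)}=O(q_*)$ and $|q_*'/q_*|\le\tau/\sqrt{T^2+\tau^2}$.

For $\tau\ge1$, the last term of (5.3) and its derivatives are $O((\tau^{-1}+T^{-1})\log L)$. For $\tau\le1$ we have $q=\operatorname{Re}\rho+O(\tau)$, and the derivatives of $q$ are $O(\log L)$. Hence $q^{(j)}=O(L)$ everywhere. Moreover, uniformly for $\tau\le L^{3/2}$,
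$$q\sim\frac2\pi\operatorname{Re}\ell(i\tau)\,\frac{q_*}T,\qquad |V'+1|\le\frac\tau{\sqrt{T^2+\tau^2}}+o(1).\tag{5.4}$$
Since $q\sim q_*$ for $1\le\tau\le L^{3/2}$, and $\omega\log q_*-u$ is decreasing, (b) follows.

Next we treat the factor $\Theta$. In case (II) let $D:=|\operatorname{Re}\Phi(i\tau)|$. In case (I) let $D$ be the distance from $\Phi(i\tau)$ to the negative imaginary half-axis. By (4.6) and (4.7),
$$D\ge C^{-1}\max(h,\ w\operatorname{Re}\rho(i\tau)).$$
By (4.9), on the disc of radius $D/2$ about $\Phi(i\tau)$ the function $\Theta(\Phi)e^{-\Phi}$ equals a unimodular constant times $1+O(1/D)$. By (4.5), all derivatives of $\Phi(i\tau)$ in $u$ are $O(D)$. Cauchy's estimates now give
$$\Theta(\Phi(i\tau))=\text{const}\cdot e^{\Phi(i\tau)}(1+r(u)),\qquad r^{(j)}=O(1/h)\quad(j\ge0).$$
Together with (4.2), (4.3) and (4.5), this yields the bounds on $A^{(j)}$ and $\arg A$.

For the size of $A$, put $\eta:=\langle\log(s+s_0)\rangle-\log\tau$. Then
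$$\max(0,\log(s_0/\tau))\le\eta\le\log(1+s_0/\tau).$$
Since $\ell$ varies by $O(1)$ on a quarter circle,
$$\frac\pi2\langle\rho\rangle=L+\alpha\log\tau+\alpha\eta-\alpha\langle\log(1+s)\rangle+\gamma\log\operatorname{Re}\ell(i\tau)\pm\beta b\log L+o(1).$$
Inserting this in (4.6) and using (4.3) gives (5.2). Combining it with (5.4) gives, for $\tau\le T/\delta$,
$$\log\Omega=-\alpha\eta\mp\beta b\log L\pm\frac{\tau^2}{1+\tau^2}\log L+\alpha\langle\log(1+s)\rangle+O(\tau/T)+o(1).$$
In this range the third, fourth and fifth terms together have modulus at most $(2\alpha+3)\frac\tau{1+\tau}\log L$, which is at most $\beta b\log L$. Since $\eta\ge0$, and $\eta\le1/L$ for $\tau\ge Ls_0$, (c) follows. ∎

**Lemma 4.** *Let $\beta$ be sufficiently large, and then $P$. Uniformly for $u\le\log(T/\delta)$,*
$$R(e^{V(u)})=\varepsilon\,\Omega(u)\big(\cos\Psi(u)+o(1)\big)+o(\varepsilon),\qquad\Psi:=\vartheta-\omega q+\arg A+\arg B(q).\tag{5.5}$$
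*With the upper sign, $R(x)=o(\varepsilon)$ uniformly for all remaining $x>0$.*

*Proof.* Let $\psi$ be smooth and even, equal to $0$ on $[-2,2]$ and to $1$ outside $[-3,3]$. Then
$$K(e^v)=K_0(v)+\frac1{2\pi}\int\psi(\xi)M(\xi)e^{-i\xi v}\,d\xi,\tag{5.6}$$
where $K_0$ is real and bounded, with spectrum in $[-3,3]$. Such a function is entire, and it is bounded with all its derivatives on horizontal strips.

Truncate the integral in (5.6) to $|\xi|\le X$, apply (4.10), and let $X\to\infty$. This is permitted because all derivatives of $G$ are integrable by Lemma 3(a). We obtain $R(e^v)=2\operatorname{Re}J[G]$, where
$$J[G]:=\int H(u+v)G(u)\,du+\frac1{2\pi}\int_0^\infty\psi(\xi)B(\xi)\xi^\gamma e^{i\omega(\xi\log\xi-\xi)-i\xi v}\,\widehat G(\xi)\,d\xi .$$
Here $\widehat G(\xi)=\int G(u)e^{-i\xi u}du$. The function $H$ collects $K_0(\cdot+i\pi/2)$ and the negative frequencies, which carry the factor $e^{-\pi|\xi|}$. It is bounded with all its derivatives.

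Let $v=V(u_0)$ with $u_0\le\log(T/\delta)$. Choose a smooth $\chi$ supported in $[-2/3,2/3]$ with $\sum_k\chi(u-k)=1$; then $\chi=1$ on $[-1/3,1/3]$. Put $G_k:=\chi(u-u_0-k)G$ and $q_k:=q(u_0+k)$. Let $A_k$ be the maximum of $|A|$ on the support of $G_k$. By (5.2), $\sum A_k\le\varepsilon L^C$. We distinguish three kinds of pieces.

*Pieces that meet $\tau\ge L^{3/2}$.* For every $k$, Lemma 3(a) gives $\widehat G_k(\xi)=O(A_k(1+|\xi|/L)^{-N})$ for all $N$. Hence
$$|J[G_k]|\le CL^{|\gamma|+1}A_k.\tag{5.7}$$
By (5.2), these pieces contribute $o(\varepsilon)$ in total if $P$ is large compared with $\beta$.

*The other pieces with $k\ne0$.* On such a piece $q$ is comparable to $q_k\ge h/2$. Repeated integration by parts in $u$ shows that the term with $H$ is $O(L^{-N}A_k)$ for every $N$. It also gives
$$\widehat G_k(\xi)=O\Big(A_k\Big(\frac{\log L}{q_k+\xi}\Big)^N\Big)\qquad\text{for }\xi>0,\ \ \xi/q_k\notin[1/C,C].$$
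Up to $O(L^{-N}A_k)$ we may therefore put $\xi=q_ky$ and insert a fixed smooth cutoff in $y$. What remains is a double integral with large parameter $q_k$ and phase
$$\phi(u,y)=q_k^{-1}\big(\vartheta(u)+\omega(\xi\log\xi-\xi)-\xi(u+v)\big).$$
Its derivatives of order at least two are bounded, and
$$\nabla\phi=\Big(\frac{q(u)}{q_k}-y,\ \ V(u)-v+\omega\log\frac{q_ky}{q(u)}\Big).\tag{5.8}$$
By Lemma 3(b), $|V(u)-v|\ge1/C$ on the piece. So $|\nabla\phi|\ge1/C$, and integration by parts gives $J[G_k]=O(L^{-N}A_k)$ for every $N$. These pieces also contribute $o(\varepsilon)$.

*The piece $k=0$.* The same reduction applies. By (5.8) and Lemma 3(b), the only critical point is $z_0=(u_0,1)$, and $|\nabla\phi(z)|\ge|z-z_0|/C$. The Hessian at $z_0$ is
$$\begin{pmatrix}q'/q&-1\\-1&\omega\end{pmatrix}.$$
It has determinant $V'(u_0)<0$, and hence signature $0$.

We use the stationary phase expansion [Hö, Theorem 7.7.5], which is uniform under these bounds. Its $j$th term is smaller than the leading scale by the factor $q_0^{-j}$ and involves derivatives of the amplitude at $z_0$ of order at most $2j$. The remainder after $N$ terms is $O(q_0^{-N})$ times the $C^{2N}$ norm of the amplitude. With Lemma 3(a) this gives, for every $N$,
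$$J[G_0]=\frac{B(q)\,q^\gamma A}{|V'|^{1/2}}\,e^{i(\vartheta-\omega q)}\Big|_{u=u_0}\Big(1+O\Big(\frac{\log^2L}h\Big)\Big)+O(L^{-N}A_0).$$
Since $|B(q)|\to\kappa$, this proves (5.5).

By Lemma 3(b), the remaining $x=e^v$ are those with $v<V(\log(T/\delta))$. Take the upper sign and $u_0=0$. On the pieces contained in $u\ge0$ we have $b\ge1/4$. By (5.2) and (5.7) they contribute $o(\varepsilon)$ if $\beta$ is large. On all other pieces $V-v\ge1/C$, and the second argument above applies. ∎

## 6. Proof of Theorem 2

We first count nodes and oscillations. Put $\tau_*:=4L/(\pi e)$ in case (I) and $\tau_*:=4L/\pi$ in case (II), and define
$$N(L):=\frac1{\pi^2}\Big(\frac{L^2}{2\alpha}+\frac{\gamma L}\alpha\log\frac Le+L\log\tau_*\Big),\qquad s_1:=(L^{-3}e^{-L})^{1/\alpha}.$$

Consider $|s|\le1$ on either half-axis. There $\operatorname{Re}\ell$ differs from $\max(h,L+\alpha\log|s|)$ by a function whose integral against $d|s|/|s|$ is bounded. Also $\log|\ell|=\log\operatorname{Re}\ell+O(h^{-2})$. Hence, for $s_1\le t\le Ls_0$,
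$$\frac\pi2\int_t^1\operatorname{Re}\rho\,\frac{d|s|}{|s|}=\frac{L^2}{2\alpha}+\frac{\gamma L}\alpha\log\frac Le+O(L^{1/2}).$$
Elementary integration gives
$$\int_1^T\Big(1-\frac{s^2}{T^2}\Big)^{\sigma/2}\frac{ds}s=\log\tau_*+o(1),\qquad\int_1^{T/\delta}\frac{q_*}T\,\frac{d\tau}\tau=\log\tau_*+O(\delta)+o(1).$$
Here and below, the constants in $O(\delta)$ and $O(\delta L)$ are absolute. With (4.4) and (5.3) we obtain
$$|\Phi(s_1)|=2\pi N(L)+o(L),\qquad\int_{\log(Ls_0)}^{\log(T/\delta)}q\,du=2\pi N(L)+O(\delta L)+o(L).\tag{6.1}$$

*The upper estimate.* Take the upper sign. By Lemmas 3(c) and 4, $|R|\le(1+o(1))\varepsilon$ on $(0,\infty)$. Discard the nodes below $s_1$. By Lemma 2 and (6.1), this changes $R$ by $o(\varepsilon)$ and leaves $N(L)+o(L)$ nodes.

In case (II) we first split off the part of $\varphi$ on $[1-\delta',1]$. By (5.6), $K(xs)$ is analytic and bounded in a fixed disc about $s=1$, uniformly in $x$. The Gauss rule with $k$ nodes for this part therefore has error at most $C(C\delta')^{2k}$. For $k=\lceil\delta L\rceil$ and small fixed $\delta'$ this is at most $e^{-2L}$.

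Put $\lambda_+:=1-\delta$ in case (I) and $\lambda_+:=(1-\delta)T$ in case (II). For large $L$, the remaining density satisfies
$$\varphi(s)\le(1+\delta)\,c\,\lambda_+^{-\alpha}\,m(\lambda_+s)$$
on its support. Near $0$ this holds because $\varphi\sim cs^\alpha$ and $m(s)\ge s^\alpha$ for $s\le1$. On compact sets it is ensured by the factor $L^{s/(1+s)}$ in (4.3). For large $s$ in case (I) it follows from $\log\varphi\sim-s$.

A dilation of $\mu$ and $\nu$ only rescales the argument of $R$. Lemma 1(b) thus gives, with nonnegative coefficients,
$$E_n^K(F)\le(1+\delta+o(1))\,c\,\lambda_+^{-\alpha}\varepsilon\qquad\text{if }n\ge N(L)+2\delta L.\tag{6.2}$$

*The lower estimate.* Take the lower sign, and let $u$ run from $\log(Ls_0)$ to $\log(T/\delta)$. At the two ends $q=O(\delta L)$. Throughout, $\arg A$ and $\arg B(q)$ are $O(\log L)$. By (6.1), the continuous function $\Psi$ therefore increases by $2\pi N(L)+O(\delta L)$.

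Consider the points at which $\Psi$ first reaches the successive multiples of $\pi$. Since $V$ is monotone, Lemmas 3(c) and 4 show that $R$ takes values of alternating sign and modulus at least $(1-o(1))\varepsilon$ at $2N(L)-O(\delta L)$ points.

Put $\lambda_-:=1+\delta$ in case (I) and $\lambda_-:=(1+\delta)T$ in case (II). For the same reasons as before,
$$\varphi(s)\ge(1-\delta)\,c\,\lambda_-^{-\alpha}\operatorname{Re}m(\lambda_-s)$$
for large $L$. Lemma 1(a) gives, with an absolute constant $C_0$,
$$E_n^K(F)\ge(1-\delta-o(1))\,c\,\lambda_-^{-\alpha}\varepsilon\qquad\text{if }n\le N(L)-C_0\delta L.\tag{6.3}$$

*Conclusion.* Given a large $n$, choose $L$ with $n=N(L)+tL$, where $t=2\delta$ for (6.2) and $t=-C_0\delta$ for (6.3). Then
$$\pi\sqrt{2\alpha n}=L+\gamma\log\frac Le+\alpha\log\tau_*+\alpha\pi^2t+o(1).$$
In particular $T\sim2L/\pi\sim\sqrt{8\alpha n}$, and by (5.1)
$$\varepsilon\sim2\kappa\,e^{\alpha\pi^2t}\Big(\frac{\sqrt{8\alpha n}}e\Big)^\gamma\tau_*^\alpha\,e^{-\pi\sqrt{2\alpha n}}.$$
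In case (I) we have $\tau_*\sim2\sqrt{8\alpha n}/e$, and in case (II) we have $\tau_*/T\to2$. Insert these in (6.2) and (6.3), let $n\to\infty$, and then let $\delta\to0$. This proves (2.3), and with Remark (1) also Theorem 1. ∎
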